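\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\def\para{\refstepcounter{thm}\par\medskip\noindent\textbf{\thethm .} }
\numberwithin{equation}{thm}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cU{\mathcal U}
\newcommand\Fgl{\mathfrak{gl}}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}
\newcommand\w{\omega}
\newcommand\sa{\mathsf a}
\newcommand\sfb{\mathsf b}
\newcommand\Res{\operatorname*{Res}}
\newcommand\udim{\operatorname{\underline{dim}}}

\begin{document}
\setcounter{section}{-1}

\title[Finite dimensional simple modules for toric threefolds]
{Finite dimensional simple modules of shifted quantum toroidal algebras of toric Calabi--Yau threefolds}
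\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dimer model of a toric Calabi--Yau threefold defines a family of shifted quantum toroidal algebras.
We classify their finite dimensional simple modules for every consistent dimer model and every shift, at generic parameters.
A simple highest weight module is finite dimensional if and only if, for each side of the toric diagram, the poles of its highest weight can be matched with zeros in the corresponding direction.
We compute the lowest weight by an optimal assignment problem, and we identify the Grothendieck ring with the upper cluster algebra of the periodic quiver.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\para
Finite dimensional simple modules of a quantum loop algebra are classified by Drinfeld polynomials \cite{CP}.
Kodera and Wada \cite{KW} obtained such a classification for the $(q,\mathbf Q)$-current algebras, which they related to the shifted quantum affine algebras of type $A$ of \cite{FT}.
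Hernandez \cite{H} treated the shifted quantum affine algebras of all finite types.
In these results the highest weight is a tuple of rational functions $\Psi_i(z)$, and the answer can be read as a matching condition:
one can assign distinct zeros to the poles of each $\Psi_i$, in such a way that each zero is obtained from its pole by repeating a fixed shift of the variable.

\para
A much larger family of algebras is attached to toric Calabi--Yau threefolds through dimer models \cite{LY,GLY1,GLY2,NW,N}.
It contains the shifted quantum toroidal algebras of $\Fgl_1$, $\Fgl_n$ and $\Fgl_{m|n}$.
It also contains algebras, such as the one of local $\mathbb P^2$, which do not come from a Cartan matrix.
Many of their modules have been constructed on melting crystals (see also \cite{FJMM1}, and \cite{FrM} for thin modules in the case of $\Fgl_n$).
For $\Fgl_1$, Feigin, Jimbo, Miwa and Mukhin \cite{FJMM2} began the study of the modules of finite type over a Borel subalgebra, which play the role of finite dimensional modules (cf.\ \cite{HN}).

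The purpose of this paper is to find all finite dimensional simple modules for this whole family, when the parameters are generic.

\para
Let $Q$ be the quiver of a consistent dimer model, with vertex set $I$.
Each arrow $\alpha$ carries a parameter $q_\alpha\in\CC^\times$.
Let $\wh Q$ be the quiver on $\wh I=I\times\CC^\times$ having an arrow $(i,c)\to(j,q_\alpha c)$ for each $\alpha:i\to j$.
We record a highest weight $\Psi$ by the Laurent monomial
\[
m=\prod_{(i,c)\in\wh I}x_{(i,c)}^{\operatorname{ord}_c\Psi_i},
\]
and we write $L(m)$ for the simple module (see \S\ref{sec hw}).
Thus the zeros and the poles of $m$ are vertices of $\wh Q$. They are always counted with multiplicity.

The corners of the toric diagram, in cyclic order, correspond to perfect matchings $P_k$ ($k\in\ZZ/s\ZZ$), which are sets of arrows.
Write $a\preceq_k b$ if $\wh Q$ has a path from $a$ to $b$ which avoids $P_k\cup P_{k+1}$.
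We call $m$ \emph{dominant} if, for every $k$, there is an injection $\sigma_k$ from the poles of $m$ to its zeros such that $a\preceq_k\sigma_k(a)$ for all poles $a$.

\begin{thm}[Theorem \ref{Thm class}]
The module $L(m)$ is finite dimensional if and only if $m$ is dominant.
\end{thm}

No compatibility between the matchings $\sigma_k$ is required.
For $\Fgl_1$ the theorem says that $\Psi$ must have a Drinfeld polynomial with respect to each of the three parameters $q_1,q_2,q_3$ (Corollary \ref{Cor gl1}).
For $\Fgl_n$ there are also three conditions, and one of them is the condition of \cite{KW,H}.

\para
We deduce the classification from a formula which holds for every highest weight. Put
\begin{equation}\label{def y}
y_v=\prod_{u\to v}x_u\prod_{v\to u}x_u^{-1},
\qquad
x_v^*=x_v^{-1}\Big(\prod_{u\to v}x_u+\prod_{v\to u}x_u\Big).
\end{equation}
The $q$-character $\chi(L(m))$ is the product of $m$ and a power series in the $y_v$.
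For vertices $a,b,u$ of one component of $\wh Q$, let $\nu(a,b;u)$ be the number of face cycles by which the shortest path from $a$ to $u$ through $b$ exceeds the shortest path from $a$ to $u$ (see \eqref{def nu}). Put
\begin{equation}\label{def c}
c_u(m)=\min_\sigma\sum_a\nu(a,\sigma(a);u),
\end{equation}
where $\sigma$ runs over the injections from the poles of $m$ to its zeros, both taken in the component of $u$.
We put $c_u(m)=\infty$ if there is no such injection.

\begin{thm}[Theorem \ref{Thm degree} and Corollary \ref{Cor lowest}]
The degree of $m^{-1}\chi(L(m))$ in $y_u$ is $c_u(m)$.
If $m$ is dominant, the lowest weight of $L(m)$ is $m\prod_u y_u^{c_u(m)}$.
\end{thm}

We also obtain an analogue of the description of the ring of $q$-characters due to Frenkel and Mukhin \cite{FM}.

\begin{thm}[Theorem \ref{Thm K0}]\label{Intro K0}
The $q$-characters of the finite dimensional simple modules form a $\ZZ$-basis of the upper cluster algebra of $\wh Q$,
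\[
\cU=\bigcap_{v\in\wh I}R_v,\qquad R_v=\ZZ[x_u^{\pm1}\mid u\neq v][x_v,x_v^*].
\]
\end{thm}

For $\Fgl_1$, a cluster structure on the Grothendieck ring was conjectured in \cite{FJMM2}, and it is the subject of the recent preprint \cite{X}.
We claim no priority for that case of Theorem \ref{Intro K0}.

\para
The upper bound for the degree comes from the crystal modules of \cite{FJMM1,LY,GLY1,NW}, combined by deforming the spectral parameters as in the fusion product of \cite{H}.
For the lower bound, we expand truncated $q$-characters in the generic basis of an upper cluster algebra \cite{Pl,Qi}.
The idea of comparing simple modules with generic modules of a Jacobian algebra is due to Hernandez and Leclerc \cite{HL}.
The two bounds agree because, at a fixed vertex, a presentation over the dimer algebra is a matrix over a polynomial ring in one variable, and \eqref{def c} bounds the orders of its maximal minors.

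The genericity of the parameters is used throughout. We do not treat resonant parameters, and we do not prove that cluster monomials are simple.

\section{Dimer models and dominant monomials}

In this section, we fix the notation for dimer models, and we relate dominance to the numbers $c_u(m)$.

\para
A dimer model is a bipartite graph on $\RR^2/\ZZ^2$ whose faces are discs. We assume that its nodes have valency at least $3$.
The faces of the dual quiver $Q$ are oriented cycles.
Let $\wt Q$ be the lift of $Q$ to $\RR^2$.
We assume that the model is \emph{consistent}: in $\RR^2$, no zigzag path is closed or crosses itself, and no two zigzag paths cross twice in the same order.
Every convex lattice polygon is the toric diagram of such a model \cite{IU}.

We compose paths from left to right.
Let $A$ be the path algebra of $\wt Q$ modulo the relations which identify, for each arrow, the two paths completing it to a face.
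All face cycles at a given vertex are equal in $A$. We denote them by $\w$; this symbol commutes with all paths.
A perfect matching is a set of arrows meeting each face exactly once.
For a path $p$, let $d_k(p)$ be the number of its arrows in the corner matching $P_k$. This depends only on the class of $p$ in $A$, and $d_k(\w)=1$.

We use the following known properties of consistent dimer models \cite{MR,Br,Da,IU}; see \cite{Bo} for a survey.
\begin{enumerate}
\item[(D1)] For all vertices $u,v$ there is a path $p_{uv}$ such that the elements $p_{uv}\w^r$ ($r\geq0$) form a basis of $e_uAe_v$, and every path from $u$ to $v$ is equal to one of them.
\item[(D2)] Put $d_k(u,v)=d_k(p_{uv})$. Then $\min_k d_k(u,v)=0$. Every arrow lies in some $P_k$.
\item[(D3)] If $\pi_k$ is the corner of the toric diagram corresponding to $P_k$, then
$d_k(u,u+\gamma)-d_l(u,u+\gamma)=\langle\pi_k-\pi_l,\gamma\rangle$ for $\gamma\in\ZZ^2$.
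\item[(D4)] For each vertex $v$ the complex
\[
0\to Ae_v\to\bigoplus_{v\to u}Ae_u\to\bigoplus_{u\to v}Ae_u\to Ae_v\to\CC e_v\to0
\]
is exact. The first and third maps are multiplications by arrows, and the second is given, with signs, by the paths completing two consecutive arrows at $v$ to a face.
\end{enumerate}
By (D1), the difference $d_k(p)-d_l(p)$ depends only on the endpoints of $p$.
By (D2), $\sum_kd_k$ is a grading in which all arrows have positive degree. Hence a path is equal in $A$ to only finitely many paths.
The relations involve only paths of length at least $2$, so a loop of $\wt Q$ could not be a power of $\w$.
A relation can change a $2$-cycle only if this cycle completes a loop to a face.
Therefore $\wt Q$ has neither loops nor $2$-cycles.

\para
We fix $q_\alpha\in\CC^\times$ for the arrows of $Q$, with product $1$ around each face.
Taking products along cycles gives a homomorphism $\ZZ^2\to\CC^\times$.
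\emph{We assume that it is injective.}
Then each connected component of $\wh Q$ is a copy of $\wt Q$, and we use the above notation in each component.
For $a,b,u$ in one component, define $\nu(a,b;u)$ by $p_{ab}\,p_{bu}=p_{au}\w^{\nu(a,b;u)}$. By (D2),
\begin{equation}\label{def nu}
\nu(a,b;u)=\min_j\big(d_j(a,b)+d_j(b,u)\big).
\end{equation}
Note also that $a\preceq_kb$ if and only if $d_k(a,b)=d_{k+1}(a,b)=0$.

\begin{prop}\label{Prop dominant}
A Laurent monomial $m$ is dominant if and only if $c_u(m)=0$ for all but finitely many $u$. In this case all $c_u(m)$ are finite.
\begin{proof}
We may work in one component.

Suppose that $m$ is dominant. Then injections from the poles to the zeros exist, so all $c_u(m)$ are finite.
Write $u=u_0+\gamma$, where $u_0$ belongs to a fixed finite set of vertices and $\gamma\in\ZZ^2$.
By (D3), there is a constant $C$ such that
\begin{equation}\label{estimate}
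|d_j(b,u)-d_l(b,u)-\langle\pi_j-\pi_l,\gamma\rangle|\leq C
\end{equation}
for all $j,l$ and all zeros $b$.
Hence $d_j(b,u)=0$ implies that $j$ lies in
\[
J(\gamma)=\{j\mid\langle\pi_j,\gamma\rangle\leq\textstyle\min_l\langle\pi_l,\gamma\rangle+C\}.
\]
If a set $J$ is equal to $J(\gamma)$ for infinitely many $\gamma$, then a limit of $\gamma/|\gamma|$ is a non-zero linear form whose minimum on the toric diagram is attained at all $\pi_j$ ($j\in J$).
Thus, for all but finitely many $u$, we have $J(\gamma)\subset\{k,k+1\}$ for some $k$.
By (D2), each zero $b$ then satisfies $d_k(b,u)=0$ or $d_{k+1}(b,u)=0$.
So \eqref{def nu} gives $\nu(a,\sigma_k(a);u)=0$ for all poles $a$, and $c_u(m)=0$.

Conversely, suppose that $c_u(m)=0$ for almost all $u$, and fix $k$.
Take a function $h$ on the vertices such that $h(v)-h(u)=d_k(u,v)-d_{k+1}(u,v)$.
Take $\gamma\in\ZZ^2$ whose minimum on the toric diagram is attained exactly on the side $[\pi_k,\pi_{k+1}]$.
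Let $a_0$ be a pole, and put $u=a_0+N\gamma$ with $N\gg0$.
Then $h(u)=h(a_0)$ and $c_u(m)=0$. By \eqref{estimate}, we also have $d_j(b,u)>0$ for all zeros $b$ and all $j\neq k,k+1$.

Let $\sigma$ be an injection which realizes $c_u(m)=0$. Let $a$ be a pole with $h(a)=h(a_0)$, and put $b=\sigma(a)$.
By \eqref{def nu}, we have $d_j(a,b)=d_j(b,u)=0$ for some $j\in\{k,k+1\}$.
Hence $h(b)-h(a)$ and $h(u)-h(b)$ are both non-positive or both non-negative.
Their sum is $0$, so $h(b)=h(a)$, and therefore $a\preceq_kb$.
We have thus matched the poles in each level set of $h$ with zeros in the same level set. The union of these matchings is the required $\sigma_k$.
\end{proof}
\end{prop}

\section{Crystals}

In this section, we recall the description of melting crystals by perfect matchings \cite{MR}, and compute their weights.

\para
Fix a vertex $a$. For an arrow $\alpha:u\to v$ of its component, define $\mu_a(\alpha)\geq0$ by $p_{au}\alpha=p_{av}\w^{\mu_a(\alpha)}$.
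The sum of $\mu_a$ around a face is $1$, so $\mu_a$ is the characteristic function of a perfect matching of this component.
For any function $\mu$ on arrows, let $\mu(v)$ be its sum over the arrows incident to $v$.
Incoming and outgoing arrows alternate around $v$; let $\delta_v$ be the number of each.

\begin{lem}\label{Lem mu}
We have $\mu_a(v)=\delta_v-1$ if $v\neq a$, and $\mu_a(a)=\delta_a$.
\begin{proof}
Multiply (D4) by $e_a$ on the left, and grade it so that $p_{av}\w^r$ in the last copy of $e_aAe_v$ has degree $r$.
The summand attached to an incoming arrow $\alpha$ then starts in degree $\mu_a(\alpha)$, the one attached to an outgoing arrow $\beta$ starts in degree $1-\mu_a(\beta)$, and the first term starts in degree $1$.
The lemma expresses the vanishing of the Euler characteristic in degree $0$.
\end{proof}
\end{lem}

For a finitely supported $n\in\ZZ^{\wh I}$, put $y^n=\prod_vy_v^{n_v}$.

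\begin{cor}\label{Cor independent}
If $y^n=1$, then $n=0$.
\begin{proof}
Let $a,a'$ be in one component. The function $\mu_a-\mu_{a'}$ has sum $0$ around each face, so its value on $u\to v$ is $h(u)-h(v)$ for some function $h$. By Lemma \ref{Lem mu},
\[
n_a-n_{a'}=\sum_vn_v\Big(\sum_{u\to v}h(u)-\sum_{v\to u}h(u)\Big).
\]
The coefficient of $h(u)$ on the right is the exponent of $x_u$ in $y^n$.
Thus $n$ is constant on each component, and so $n=0$.
\end{proof}
\end{cor}

We can therefore order the Laurent monomials by declaring $my^n\leq m$ for $n\geq0$.

\para
We call the monomials $x_b$, $x_a^{-1}$ and $x_bx_a^{-1}$ \emph{elementary}, where in the last case $a\neq b$ lie in one component.
We attach a poset $\cA(m)$ of \emph{atoms} to each of them.
Put $\cA(x_b)=\emptyset$.
Let $\cA(x_a^{-1})$ be the set of classes of paths starting at $a$, where $p\leq p'$ if $p'=pp''$ for a path $p''$.
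We say that $p_{au}\w^r$ lies over $u$.
Let $\cA(x_bx_a^{-1})$ be the subset of the atoms which are not $\geq p_{ab}$.
It has exactly $\nu(a,b;u)$ atoms over $u$.

Two atoms over the same vertex are comparable. So are two atoms over the ends of an arrow $\alpha:u\to v$, since
\[
p_{au}\w^r<p_{av}\w^{r+\mu_a(\alpha)}<p_{au}\w^{r+1},
\]
and since $p_{av}<p_{au}$ if $\mu_a(\alpha)=1$.
A finite order ideal is determined by the numbers $n_u$ of its atoms over $u$.
A finitely supported $n\geq0$ on the component of $a$ comes from an ideal of $\cA(x_a^{-1})$ if and only if
\begin{equation}\label{ideal}
\mu^n(\alpha):=\mu_a(\alpha)+n_u-n_v\geq0\quad\text{for all }\alpha:u\to v.
\end{equation}
Put $Z(m)=\sum_ny^n$, where $n$ runs over the finite ideals of $\cA(m)$.
By \eqref{ideal}, only finitely many of these are supported in a given finite set $S$, because every vertex can be reached by a path from outside $S$.

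\begin{lem}\label{Lem charge}
Let $m$ be elementary, and let $n$ be a finite ideal of $\cA(m)$.
The exponent of $x_v$ in $my^n$ is at least $-1$.
It is $-1$ if and only if an atom over $v$ can be added to the ideal or removed from it, and these two cases exclude each other.
\begin{proof}
Let $m=x_a^{-1}$, and let $v$ be in the component of $a$.
The exponent of $x_v$ in $y^n$ is $\mu_a(v)-\mu^n(v)$.
By Lemma \ref{Lem mu}, its exponent in $my^n$ is $\delta_v-1-\mu^n(v)$.
Now $\mu^n$ is a perfect matching, and two consecutive arrows at $v$ lie on a common face.
So $\mu^n(v)\leq\delta_v$, with equality if and only if the matched arrows at $v$ are exactly the incoming ones or exactly the outgoing ones.
By \eqref{ideal}, the first case means that an atom over $v$ can be added.
The second means that one can be removed, provided that $n_v>0$.
If we had $n_v=0$ in the second case, all outgoing arrows would belong to $\mu_a$.
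This contradicts Lemma \ref{Lem mu} if $v\neq a$. It is also impossible for $v=a$, since $\mu_a$ contains the arrows into $a$.

For $m=x_bx_a^{-1}$, the ideal has no atom over $b$, and the factor $x_b$ removes the possible pole at $b$.
An atom of $\cA(x_a^{-1})$ over $v\neq b$ which can be added belongs to $\cA(m)$. This proves the lemma.
\end{proof}
\end{lem}

\section{Highest weight modules}\label{sec hw}

In this section, we define the modules which we consider, and give two properties of their $q$-characters.

\para
For $i,j\in I$, put
\[
g_{ij}(z,w)=\epsilon_{ij}(z,w)\,
\frac{\prod_{\alpha:i\to j}(w-q_\alpha z)}{\prod_{\beta:j\to i}(z-q_\beta w)}.
\]
Here the $\epsilon_{ij}$ are any scalar multiples of Laurent monomials satisfying $\epsilon_{ij}(z,w)\epsilon_{ji}(w,z)=1$. They allow for different normalizations, and our results do not depend on them.
We have $g_{ij}(z,w)g_{ji}(w,z)=1$ and $g_{ii}(z,z)=\pm1$.
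Call $i$ odd if $g_{ii}(z,z)=1$. Put $s_{ij}=-1$ if $i$ and $j$ are both odd, and $s_{ij}=1$ otherwise. Thus $g_{ii}(z,z)=-s_{ii}$.

We treat all shifts at once, and include the usual rationality properties in the definition.

\begin{definition}
A module is a graded vector space $V=\bigoplus_{\mathbf n\in\ZZ^I}V_{\mathbf n}$ with $\dim V_{\mathbf n}<\infty$, equipped with the following operators for $i\in I$.
\begin{enumerate}
\item[(i)] On each $V_{\mathbf n}$, invertible operator-valued rational functions $\psi_i(z)$, all of whose values commute.
\item[(ii)] Operators $e_i(r)$ and $f_i(r)$, linear in $r\in\CC[w^{\pm1}]$, which lower and raise $\mathbf n_i$ by one, respectively. On each $V_{\mathbf n}$ they vanish for $r$ in some non-zero ideal.
\end{enumerate}
They are subject to the relations
\begin{align*}
\tag{R1}
&\psi_i(z)f_j(r)=f_j\big(r\,g_{ij}(z,w)\big)\psi_i(z),\qquad
\psi_i(z)e_j(r)=e_j\big(r\,g_{ij}(z,w)^{-1}\big)\psi_i(z),\\
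\tag{R2}
&e_i(r)f_j(r')-s_{ij}f_j(r')e_i(r)=\delta_{ij}\sum_{c\in\CC^\times}\Res_{w=c}\,r(w)r'(w)\psi_i(w)\frac{dw}{w}.
\end{align*}
In {\rm(R1)}, $g_{ij}(z,w)$ is taken modulo the ideal in {\rm(ii)}.
\end{definition}

The Drinfeld generators are $e_i(w^t)$, $f_i(w^t)$ and the coefficients of the expansions of $\psi_i(z)$ at $\infty$ and $0$.
The algebras of \cite{GLY2,NW,N} have further relations among the $e$'s and among the $f$'s.
We do not need them, because (R1) and (R2) already determine a simple module from its highest weight.
Submodules are understood to be graded.

\para
Let $\Psi=(\Psi_i(z))_{i\in I}$ be a tuple of non-zero rational functions.
A module has \emph{highest weight} $\Psi$ if it is generated by a vector $v_0\neq0$ of degree $0$ such that $e_i(r)v_0=0$ and $\psi_i(z)v_0=\Psi_i(z)v_0$.
By (R1) and (R2), it is then spanned by the monomials in the $f$'s applied to $v_0$, and it has a unique simple quotient.
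Two simple modules of highest weight $\Psi$ are isomorphic, as one sees from the submodule of their direct sum generated by the sum of the highest weight vectors.

One may shift the grading of a module, or replace $\psi_i(z)$ and $e_i(r)$ by $\kappa z^t\psi_i(z)$ and $\kappa e_i(w^tr)$, where $\kappa\in\CC^\times$ and $t\in\ZZ$.
We call these operations \emph{twists}.
Up to a twist, the simple module of highest weight $\Psi$ depends only on the monomial $m$ of $\Psi$, and we denote it by $L(m)$. Its existence is part of Proposition \ref{Prop upper}.
Every finite dimensional simple module is a twist of some $L(m)$, since its component of smallest total degree contains a homogeneous common eigenvector of the $\psi_i(z)$.

\para\label{local}
By the Chinese remainder theorem, we can write $e_i(r)=\sum_ce_{(i,c)}(r)$ and $f_i(r)=\sum_cf_{(i,c)}(r)$, where the summands depend only on a jet of $r$ at $c$.
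For $v=(i,c)$, the operators $e_v(r)$ and $f_v(r')$ satisfy (R1), and they satisfy (R2) with the residue at $c$ only.
By (R1), $f_v(r)$ maps the generalized eigenspace of the $\psi_j(z)$ with eigenvalues $\Phi_j(z)$ to the one with eigenvalues $\Phi_j(z)g_{ji}(z,c)$.
This multiplies the monomial by $y_v$. Similarly $e_v(r)$ multiplies it by $y_v^{-1}$.
By Corollary \ref{Cor independent}, we obtain a decomposition into generalized eigenspaces, and the $q$-character:
\[
L(m)=\bigoplus_{n\geq0}L(m)_n,\qquad\chi(L(m))=m\sum_n\dim L(m)_n\;y^n.
\]
For $S\subset\wh I$, let $L(m)_S$ be the sum of the $L(m)_n$ with $n$ supported in $S$, and let $\chi_S(L(m))$ be the corresponding part of the $q$-character.
The space $L(m)_S$ is stable under the $\psi_j(z)$ and under $e_v(r),f_v(r)$ for $v\in S$.

\begin{prop}\label{Prop upper}
The module $L(m)$ exists for every Laurent monomial $m$.
If $m=m_1\cdots m_N$ with all $m_l$ elementary, then each coefficient of $m^{-1}\chi(L(m))$ is at most the corresponding coefficient of $Z(m_1)\cdots Z(m_N)$.
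In particular, $L(m)_S$ is finite dimensional for finite $S$.
\begin{proof}
See Appendix \ref{App upper}.
\end{proof}
\end{prop}

\begin{prop}\label{Prop rank one}
If $S$ is finite and $v\in S$, then $\chi_S(L(m))\in R_v$.
\begin{proof}
See Appendix \ref{App rank one}.
\end{proof}
\end{prop}

\section{A connection with upper cluster algebras}

In this section, we bound from below the size of an element of an upper cluster algebra in terms of a maximal monomial.

\para
Let $S\subset\wh I$ be finite. We regard the vertices outside $S$ as frozen, and invert their variables.
Only finitely many of them occur in the exchange relations.
The exchange matrix has full rank by Corollary \ref{Cor independent}.
By \cite[Corollary 1.9 and Lemma 4.1]{BFZ}, the upper cluster algebra is therefore
\[
\cU_S=\bigcap_{v\in S}R_v.
\]
It follows that $\cU=\bigcap_S\cU_S$ consists of the elements which are Laurent polynomials in every cluster obtained from $\wh Q$ by finitely many mutations.

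Let $A_S$ be the quotient of the direct sum of the algebras $A$ of all components by the idempotents $e_u$ ($u\notin S$).
It is the Jacobian algebra of the full subquiver $Q_S$ on $S$, with the signed sum of the faces contained in $Q_S$ as potential.

\begin{lem}\label{Lem window}
The algebra $A_S$ is finite dimensional, its potential is non-degenerate, and $Q_S$ has a green-to-red sequence.
\begin{proof}
We may assume that $S$ lies in one component. Take a vertex $o\notin S$ of it.
For $r\geq\nu(u,o;v)$, the path $p_{uv}\w^r$ factors through $o$.
Hence $A_S$ is finite dimensional. Being positively graded, it is equal to its completion.
If $u\to v$ is an arrow, then $e_u\w^r$ and $e_v\w^r$ ($r\geq1$) differ by a commutator.
So every cycle is congruent modulo commutators to some $e_o\w^r$, which is $0$ in $A_S$.
This means that the potential is rigid, and rigid potentials are non-degenerate \cite[Corollary 8.2]{DWZ}.

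Cut the lifted bipartite graph along a large circle which is transverse to it and surrounds the faces corresponding to $S$.
We obtain a plabic graph whose trips are segments of zigzag paths.
It is reduced by consistency and \cite[Theorem 13.2]{Po}.
The quiver on the inner faces of a reduced plabic graph has a green-to-red sequence \cite{FS}, and this property passes to full subquivers \cite{Mu}.
\end{proof}
\end{lem}

\para\label{generic}
For a Laurent monomial $m$, let $M_S(m)$ be the cokernel of a general homomorphism
\begin{equation}\label{presentation}
\bigoplus_be_bA_S\longrightarrow\bigoplus_ae_aA_S,
\end{equation}
where $b$ and $a$ run over the zeros and the poles of $m$ in $S$. Put
\[
G_S(m)=m\sum_n\operatorname{Eu}\big(\operatorname{Quot}_nM_S(m)\big)\,y^n,
\qquad
\ell_S(m)=m\,y^{\udim M_S(m)}.
\]
Here $\operatorname{Eu}$ is the Euler characteristic, and $\operatorname{Quot}_n$ is the variety of quotient modules of dimension vector $n$.
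Thus $m$ is the largest monomial of $G_S(m)$ and $\ell_S(m)$ is the smallest, and both have coefficient $1$.

The following theorem is due to Qin, and relies on the mutation invariance of generic characters \cite[Theorem 1.3]{Pl}.
It holds for any quiver with a non-degenerate potential, a green-to-red sequence and an exchange matrix of full rank. So it applies here by Lemma \ref{Lem window}.

\begin{thm}[{\cite[Theorems 1.2.1 and 1.2.3, and \S3]{Qi}}]\label{Thm Qin}
The elements $G_S(m)$ form a $\ZZ$-basis of $\cU_S$, and the map $m\mapsto\ell_S(m)$ is injective.
\end{thm}

In the terminology of \cite{Qi}, $\ell_S(m)$ is the codegree of $G_S(m)$ in the initial seed $t$.
It determines the degree in the seed $t[-1]$, and hence the tropical point at which $G_S(m)$ is pointed. This is the second assertion.

\begin{cor}\label{Cor no cancellation}
If $m$ is maximal among the monomials of $F\in\cU_S$, then $F$ has a monomial which is $\leq\ell_S(m)$.
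\begin{proof}
Write $F=\sum_{m'\in E}\kappa_{m'}G_S(m')$ with $E$ finite and all $\kappa_{m'}\neq0$.
The maximal elements of $E$ occur in $F$, and every monomial of $F$ lies below one of them. Hence $m\in E$.
Among the $m'\in E$ with $\ell_S(m')\leq\ell_S(m)$, choose one for which $\ell_S(m')$ is minimal.
If $\ell_S(m')$ occurs in $G_S(m'')$ with $m''\in E$, then $\ell_S(m'')\leq\ell_S(m')$. So these are equal, and $m''=m'$.
Therefore $\ell_S(m')$ occurs in $F$.
\end{proof}
\end{cor}

\begin{lem}\label{Lem cokernel}
Given $m$, $u$ and $N\geq0$, there is a finite set $S_0$ such that
\[
\dim M_S(m)e_u\geq\min\{c_u(m),N\}
\]
for every finite $S\supset S_0$.
\begin{proof}
Only the component of $u$ matters.
Let $S_0$ consist of $u$, the zeros and the poles of $m$, and the vertices of all paths which are equal to $p_{au}\w^r$ for a pole $a$ and some $r<N$.
For $S\supset S_0$, the kernel of $e_aAe_u\to e_aA_Se_u$ is contained in $p_{au}\w^N\CC[\w]$.

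Lift \eqref{presentation} to $A$, and multiply it by $e_u$ on the right.
In the bases $p_{bu}$ and $p_{au}$, we get a matrix $\Phi$ over $\CC[\w]$ whose $(a,b)$-entry is divisible by $\w^{\nu(a,b;u)}$.
Let $C$ be its cokernel over $\CC[[\w]]$.
The length of $C$ is the least order of a minor of $\Phi$ using all rows, and it is infinite if there is no such non-zero minor.
Expanding the minors, we see that this length is at least $c_u(m)$.
Finally, $M_S(m)e_u$ surjects onto $C/\w^NC$, which is either equal to $C$ or of length at least $N$.
\end{proof}
\end{lem}

\section{Finite dimensional simple modules}

In this section, we prove the main results and give some examples.

\begin{thm}\label{Thm degree}
For every Laurent monomial $m$ and every $u\in\wh I$, we have
\[
\sup\{n_u\mid L(m)_n\neq0\}=c_u(m).
\]
\begin{proof}
Let $\sigma$ be an injection as in \eqref{def c}.
Write $m$ as the product of the monomials $x_{\sigma(a)}x_a^{-1}$, the remaining zeros, and the poles in other components.
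Only the posets of the first factors have atoms over $u$, and they have $\nu(a,\sigma(a);u)$ of them.
So Proposition \ref{Prop upper} gives the inequality $\leq$.

For finite $S$, we have $\chi_S(L(m))\in\cU_S$ by Proposition \ref{Prop rank one}, and $m$ is its largest monomial.
By Corollary \ref{Cor no cancellation}, we have $L(m)_n\neq0$ for some $n\geq\udim M_S(m)$.
Lemma \ref{Lem cokernel} now gives the inequality $\geq$.
\end{proof}
\end{thm}

\begin{thm}\label{Thm class}
The module $L(m)$ is finite dimensional if and only if $m$ is dominant.
Hence $m\mapsto L(m)$ is a bijection from the dominant monomials to the finite dimensional simple modules, taken up to isomorphism and twist.
\begin{proof}
Each $L(m)_n$ is finite dimensional.
By Theorem \ref{Thm degree}, only finitely many of them are non-zero if and only if the $c_u(m)$ are all finite and almost all zero.
By Proposition \ref{Prop dominant}, this means that $m$ is dominant.
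\end{proof}
\end{thm}

\begin{cor}\label{Cor lowest}
If $m$ is dominant, then $m\prod_uy_u^{c_u(m)}$ is the smallest monomial of $\chi(L(m))$, and its coefficient is $1$.
\begin{proof}
Take a maximal $n$ with $L(m)_n\neq0$, and a common eigenvector of the $\psi_i(z)$ in $L(m)_n$.
It is killed by the $f$'s, so the monomials in the $e$'s applied to it span $L(m)$.
Hence $\dim L(m)_n=1$, and $L(m)_{n'}\neq0$ implies $n'\leq n$.
Theorem \ref{Thm degree} gives $n_u=c_u(m)$.
\end{proof}
\end{cor}

\begin{thm}\label{Thm K0}
The elements $\chi(L(m))$, for $m$ dominant, form a $\ZZ$-basis of $\cU$.
Thus $\chi$ identifies the Grothendieck group of the finite dimensional modules, taken up to twist, with the ring $\cU$.
\begin{proof}
These elements belong to $\cU$ by Proposition \ref{Prop rank one}.
They are linearly independent because their largest monomials are distinct.

For $F\in\cU$, let $H(F)$ be the set of all $m'$ such that $m_1\leq m'\leq m_2$ for some monomials $m_1,m_2$ of $F$. This set is finite.
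We prove by induction on $|H(F)|$ that $F$ is in the span.
Let $m$ be a maximal monomial of $F$, with coefficient $\kappa$.
Take finite sets $S_1\subset S_2\subset\cdots$ which exhaust the components containing the zeros and poles of $m$.
By Corollary \ref{Cor no cancellation}, some monomial $my^n$ of $F$ is $\leq\ell_{S_t}(m)$ for infinitely many $t$.
By Lemma \ref{Lem cokernel}, we have $c_u(m)\leq n_u$ for all $u$.
So $m$ is dominant by Proposition \ref{Prop dominant}, and all monomials of $\chi(L(m))$ lie between $my^n$ and $m$ by Theorem \ref{Thm degree}.
It follows that
\[
H\big(F-\kappa\chi(L(m))\big)\subset H(F)\setminus\{m\},
\]
which completes the induction.
\end{proof}
\end{thm}

The next corollary shows that shifts are needed in order to have non-trivial finite dimensional modules.

\begin{cor}
If $m\neq1$ and $L(m)$ is finite dimensional, then $m$ has more zeros than poles.
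\begin{proof}
Otherwise all $\sigma_k$ are bijections. Put $D_j^k=\sum_ad_j(a,\sigma_k(a))$.
In each component, $d_j(a,b)-d_{j+1}(a,b)$ has the form $h(b)-h(a)$. Hence $D_j^k-D_{j+1}^k$ does not depend on $k$.
It vanishes for $k=j$, and therefore $D_j^k=D_k^k=0$ for all $j,k$.
By (D2), each pole $a$ is then equal to the zero $\sigma_k(a)$. Thus $m=1$.
\end{proof}
\end{cor}

\para
For $\CC^3$, the quiver $Q$ has one vertex and three loops, with parameters satisfying $q_1q_2q_3=1$.
Each corner matching is a single loop, so each order $\preceq_k$ is generated by the remaining loop.
Theorem \ref{Thm class} takes the following form.

\begin{cor}\label{Cor gl1}
The simple module of highest weight $\Psi(z)$ of shifted quantum toroidal $\Fgl_1$ is finite dimensional if and only if there are Laurent polynomials $\varphi_t,\theta_t$ such that
\[
\Psi(z)=\theta_t(z)\,\frac{\varphi_t(q_t^{-1}z)}{\varphi_t(z)}\qquad\text{for each }t=1,2,3.
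\]
\end{cor}

A dominant monomial with one pole has at least three zeros.
The monomial with poles $1$ and $q_1q_2^{-1}$ and with zeros
\[
q_1,\quad q_2,\quad q_3,\quad q_1^2q_2^{-1},\quad q_1q_2^{-1}q_3
\]
is dominant, because the zero $q_1$ serves the first pole for $t=1$ and the second for $t=2$.
So dominant monomials are not in general products of dominant monomials with at most one pole.

\para
For $(\CC^2/\ZZ_n)\times\CC$, which gives quantum toroidal $\Fgl_n$, we have $I=\ZZ/n\ZZ$.
The three matchings send a pole $(i,c)$ to zeros of the form
\[
(i+r,q_1^rc),\qquad(i,q_2^rc),\qquad(i-r,q_3^rc)\qquad(r>0).
\]
With $q_2=q^{-2}$, the middle condition is the one which appears in \cite{KW,H}.
For local $\mathbb P^2$ we have $I=\ZZ/3\ZZ$, and the three matchings send $(i,c)$ to zeros of the form $(i+r,q_t^rc)$, for $t=1,2,3$.

\appendix

\section{A proof of Proposition \ref{Prop upper}}\label{App upper}

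\para
Put $O=\CC[[t]]$ and $K=\CC((t))$. We first construct a module over $K$.
Let $\cA$ be the disjoint union of the posets $\cA(m_l)$.
To an atom $\sa\in\cA(m_l)$ over $(i,c)$, we attach the color $i_\sa=i$ and the position $c_\sa=(1+lt)c$.
Let $\Psi^\emptyset$ be obtained from $m_1\cdots m_N$ by replacing each $x_{(i,c)}$ in $m_l$ by the factor $z-(1+lt)c$ in the $i$-th entry.
For a finite ideal $\lambda$ of $\cA$, put
\[
\Psi_i^\lambda(z)=\Psi_i^\emptyset(z)\prod_{\sa\in\lambda}g_{i,i_\sa}(z,c_\sa).
\]
The factors belonging to different $l$ have no common zero or pole in $K^\times$.
By Lemma \ref{Lem charge}, the poles of $\Psi_i^\lambda$ in $K^\times$ are simple, and they correspond bijectively to the atoms of color $i$ which can be added to $\lambda$ or removed from it.

If $\sa$ and $\sfb$ are incomparable, they belong to different $\cA(m_l)$ or lie over non-adjacent vertices. Hence
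$g(\sa,\sfb)=g_{i_\sa i_\sfb}(c_\sa,c_\sfb)$ belongs to $K^\times$.
Choose any total order on $\cA$. If $\sa$ can be added to $\lambda$, put
\[
F(\lambda,\sa)=\prod_\sfb s_{i_\sa i_\sfb}\,g(\sa,\sfb),
\qquad
E(\lambda,\sa)=F(\lambda,\sa)^{-1}\Res_{z=c_\sa}\Psi^\lambda_{i_\sa}(z)\frac{dz}z,
\]
where $\sfb$ runs over the atoms of $\lambda$ which are incomparable with $\sa$ and precede it in the total order.
Let $V_K$ have the basis $|\lambda\rangle$, graded by the numbers of atoms of each color. Define
\begin{gather*}
\psi_i(z)|\lambda\rangle=\Psi_i^\lambda(z)|\lambda\rangle,\qquad
f_i(r)|\lambda\rangle=\sum_\sa r(c_\sa)F(\lambda,\sa)|\lambda+\sa\rangle,\\
e_i(r)|\lambda\rangle=\sum_\sa r(c_\sa)E(\lambda-\sa,\sa)|\lambda-\sa\rangle,
\end{gather*}
where $\sa$ runs over the atoms of color $i$ which can be added or removed, respectively.

The relation (R1) is clear.
The diagonal entries of (R2) follow from the description of the poles and from $g_{ii}(z,z)=-s_{ii}$.
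Unions and intersections of ideals are ideals. So an off-diagonal entry goes from $|\lambda+\sa\rangle$ to $|\lambda+\sfb\rangle$, where $\sa\neq\sfb$ can both be added to $\lambda$ and are therefore incomparable.
This entry vanishes if
\[
\frac{F(\lambda+\sa,\sfb)}{F(\lambda,\sfb)}\,g(\sa,\sfb)
=s_{i_\sa i_\sfb}\frac{F(\lambda+\sfb,\sa)}{F(\lambda,\sa)}.
\]
This holds whichever of $\sa,\sfb$ comes first, because $g(\sa,\sfb)g(\sfb,\sa)=1$.

\para
Let $V_O$ be the $O$-span of the monomials in the $f_i(r)$, with $r\in O[w^{\pm1}]$, applied to $|\emptyset\rangle$.
On a given graded piece, $f_i(r)$ depends only on the class of $r$ in an algebra $O[w^{\pm1}]/\prod_\sa(w-c_\sa)$, which is finite over $O$.
Hence the graded pieces of $V_O$ are free of finite rank.
Put
\[
O'=O[z^{\pm1},(z-c)^{-1}\mid c\in O^\times].
\]
The function $g_{ji}(z,w)$ belongs to the above finite algebra tensored with $O'$.
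By (R1) and induction on the degree, the $\psi_j(z)$ act on $V_O$ by matrices over $O'$.
For $\phi\in O'$, the sum of the residues of $\phi\,dz/z$ in $K^\times$ is the difference of the constant terms of the expansions of $\phi$ at $\infty$ and $0$.
It lies in $O$, and it commutes with reduction modulo $t$.
By (R2), $V_O$ is thus stable under the $e_i(r)$, and $V_O/tV_O$ is a highest weight module with monomial $m$.

Its simple quotient is $L(m)$.
The eigenvalues of the $\psi_i(z)$ on $V_O/tV_O$, counted with multiplicity, are the reductions of those on $V_O\otimes K\subset V_K$.
This gives the inequality in Proposition \ref{Prop upper}.
The last assertion follows since each $Z(m_l)$ has only finitely many terms supported in $S$. \qed

\section{A proof of Proposition \ref{Prop rank one}}\label{App rank one}

\para
Fix $v=(i,c)$.
By a $v$-module we mean a finite dimensional $\ZZ$-graded space with operators $\psi_j(z)$ ($j\in I$) of degree $0$ and $e_v(r),f_v(r)$ ($r\in\CC[[w-c]]$) of degree $-1,1$, which satisfy the relations in \ref{local}.
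The space $L(m)_S$, graded by $n_v$, is a $v$-module.
As in \S\ref{sec hw}, a simple $v$-module has a highest weight $\Psi$, which determines it up to a shift of the grading.
Let $m'$ be the monomial of $\Psi$, and let $k\geq0$ be the order of the pole of $\Psi_i$ at $c$, with $k=0$ if there is no pole.
We show that the character of this simple $v$-module is $m'(1+y_v)^k$.
This element belongs to $R_v$ by \eqref{def y}, so the proposition follows by taking a composition series.

\para
Since $\wh Q$ has no loops, $-s_{ii}g_{ii}(w,w')$ is a power series in $w-c$ and $w'-c$ with constant term $1$.
Let $\zeta(w,w')$ be its square root with constant term $1$. Then $\zeta(w,w')\zeta(w',w)=1$.
Put $R=\CC[w]/(w-c)^k$, and let $V_n$ be the space of antisymmetric elements $\xi(w_1,\dots,w_n)$ of $R^{\otimes n}$.
Let $\psi_j(z)$ act on $V_n$ as multiplication by $\Psi_j(z)\prod_lg_{ji}(z,w_l)$.
For $\xi\in V_n$ and $\eta\in V_{n+1}$, put
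\begin{align*}
f_v(r)\xi&=\sum_{l=1}^{n+1}(-1)^{l-1}r(w_l)\prod_{l'\neq l}\zeta(w_l,w_{l'})\;\xi(w_1,\dots,\wh{w_l},\dots,w_{n+1}),\\
e_v(r)\eta&=(-s_{ii})^n\Res_{w=c}\;r(w)\Psi_i(w)\prod_{l=1}^n\zeta(w,w_l)\;\eta(w,w_1,\dots,w_n)\frac{dw}w.
\end{align*}
The relation (R1) is immediate.
In $e_v(r)f_v(r')\xi$, the term in which $r'$ is evaluated at $w$ is the residue of $rr'\psi_i(w)\xi\,dw/w$, because $-s_{ii}\zeta^2=g_{ii}$.
In each of the other terms the factors $\zeta(w,w_l)$ and $\zeta(w_l,w)$ cancel, and these terms add up to $s_{ii}f_v(r')e_v(r)\xi$.
Hence $V=\bigoplus_nV_n$ is a $v$-module.

The pairing $\Res_{w=c}rr'\Psi_i\,dw/w$ on $R$ is perfect, and $\zeta$ is a unit.
So no non-zero element of $V_{n+1}$ is killed by all $e_v(r)$, and every non-zero submodule contains $V_0=\CC$.
Up to terms of higher order in the $w_l-c$, the operator $f_v(r)$ is exterior multiplication by $r$. So $V_0$ generates $V$.
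Therefore $V$ is simple of highest weight $\Psi$.
Since $\dim V_n=\binom kn$, its character is $m'(1+y_v)^k$. \qed

\end{document}
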